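# Norms of primes and the fibration method over number fields

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the fibration method for rational points works over every number field when all non-split fibres lie over rational points, with at most one exception of degree two. We also prove that it works for every fibration of rank at most three. The fields that split the fibres are arbitrary. The main analytic tool is the Gowers uniformity of relative norms of prime elements.

## 1. Introduction

Let $k$ be a number field. Colliot-Thélène conjectured that the rational points of a smooth proper rationally connected $k$-variety are dense in its Brauer–Manin set. The basic inductive step towards this conjecture is the following open problem [HWW, Question 1.2].

**Question.** Let $\mathcal X$ be a smooth proper irreducible $k$-variety, and let $f:\mathcal X\to\mathbf P^1_k$ be dominant with rationally connected geometric generic fibre. Suppose that $\mathcal X_c(k)$ is dense in $\mathcal X_c(\mathbf A_k)^{\rm Br}$ for all but finitely many $c\in\mathbf P^1(k)$. Is $\mathcal X(k)$ dense in $\mathcal X(\mathbf A_k)^{\rm Br}$?

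A fibre is *split* if it contains a geometrically integral open subset. The *rank* of $f$ is the sum of the degrees of the closed points with non-split fibre.

### Previous results

The answer was known to be yes in the following cases.

* For any $k$: rank at most 2; and rank 3 if the fibres, except possibly one over a rational point, are split by quadratic extensions. This is due to Harpaz, Wei and Wittenberg [HWW], extending work of Skorobogatov, Harari and Colliot-Thélène–Skorobogatov.
* For $k=\mathbf Q$: all non-split fibres over rational points (Harpaz–Wittenberg [HW], using work of Matthiesen [M] and Browning–Matthiesen [BM]).
* For $k=\mathbf Q$: one rational and one quadratic point (Browning–Schindler [BS]); and one cubic point if the splitting field is cyclic, or almost abelian and non-abelian [HWW].
* For any $k$: rational points only, under the abelian splitting and fibre hypotheses of [HSW] (Kai [K]).
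* For $k=\mathbf Q$: rational points and one imaginary quadratic point, under additional hypotheses of the kind in [HSW] (Achenjang–Woo [AW]). They leave the unrestricted statement open.

### New results

**Theorem A.** *Over every number field, the Question has a positive answer in each of the following cases:*

1. *all non-split fibres lie over rational points, with at most one exception, which lies over a point of degree 2;*
2. *the rank of $f$ is at most 3.*

The theorems of Sansuc and Borovoi [Bo] supply the hypothesis on the fibres in the next statement.

**Corollary.** *Colliot-Thélène's conjecture holds for $\mathcal X$ if $f$ satisfies (1) or (2) and its generic fibre is birational to a homogeneous space of a connected linear group with connected geometric stabilisers.*

This includes conic bundles. It also includes smooth proper models of $N_{K/k}(\xi)=P(t)$, where $K/k$ is any extension of number fields and $P$ is a product of linear factors and a power of one quadratic.

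Theorem A follows from a strong approximation theorem. Let $P_0,\dots,P_r\in k[t]$ be distinct, monic and irreducible. Put $k_i=k[t]/(P_i)$, and let $a_i$ be the class of $t$. Choose $b_i\in k_i^\times$ and finite field extensions $L_i/k_i$, of degrees $d_i$. Let $\mathcal W$ be the $k$-variety given by
$$\lambda-a_i\mu=b_iN_{L_i/k_i}(\xi_i)\qquad(0\le i\le r),\tag{1}$$
where $(\lambda,\mu)\ne(0,0)$ and each $\xi_i\in R_{L_i/k}\mathbf A^1$ has at most one vanishing geometric coordinate. This is the smooth, geometrically irreducible variety of [HW, §9.2.2].

**Theorem B.** *Suppose the degrees of the $P_i$ are $(1,\dots,1)$, $(2,1,\dots,1)$ or $(3)$. Then $\mathcal W$ satisfies strong approximation off every finite place $v_0$. That is, $\mathcal W(k)$ is dense in the projection of $\mathcal W(\mathbf A_k)$ away from $v_0$.*

By [HW, Corollary 9.10], this proves the Harpaz–Wittenberg conjecture [HW, Conjecture 9.1] for these degrees over all number fields.

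**Theorem B implies Theorem A.** Choose a coordinate for which the fibre at infinity is split. Let the $P_i$ define the points with non-split fibre, or one rational point if there are none. By [HWW, Proposition 6.1], strong approximation for $\mathcal W$ off every finite place implies Conjecture $\mathrm F_+$ of that paper for the same data. By [HWW, §4, Theorem 4.1 and its corollaries], Conjecture $\mathrm F_+$ for these points and all auxiliary data gives a positive answer to the Question. ∎

### Method

Frei and Tinková [FT] impose non-abelian splitting conditions in the Green–Tao theorem by passing to primes of a larger field. They use the fact that composition with a norm form preserves equidistribution of nilsequences, a principle going back to Matthiesen and to [BM]. In §3 we apply this idea to relative norms. Kai's theorem, applied in the larger field, replaces all Type I and Type II estimates there. As in Bienvenu [Bi], we allow moduli as large as a power of the logarithm.

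At the point of degree 2 or 3 we take a product of two primes. This creates a bilinear sum, as in [BHB], [FH] and [GS]. The use of a cross product in §6 is borrowed from Heath-Brown [HB].

## 2. Preliminaries

### Notation

For a number field $K$, fix a basis $\mathcal O_K\cong\mathbf Z^{[K:\mathbf Q]}$. Put $K_\infty=K\otimes\mathbf R$ and $\operatorname{Nm}=|N_{K/\mathbf Q}|$. Call $x\in\mathcal O_K$ *prime* if $\operatorname{Nm}x$ is a rational prime. Set $\Lambda_K(x)=\log\operatorname{Nm}x$ for such $x$, and $\Lambda_K(x)=0$ otherwise. Let $\kappa_K$ be the residue of the Dedekind zeta function at 1, and put
$$\delta_K(q)=\prod_{\mathfrak p\mid q}\Big(1-\frac1{\operatorname{Nm}\mathfrak p}\Big),\qquad 
\nu_K^{q,z}(x)=\prod_{p<z,\ p\nmid q}\frac{1_{p\nmid \operatorname{Nm}x}}{\delta_K(p)}.$$

Throughout, $T\to\infty$, $\mathcal L=\log T$ and $w=\log\log T$. A quantity is *polylog* if it is at most $\mathcal L^{O(1)}$. It is *negligible* if it is $O(\mathcal L^{-A})$ for every $A$. A positive polylog integer $q$ has $O(w/\log w)$ prime factors exceeding $w$, so
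$$\sum_{p\mid q,\ p>w}1/p=o(1).\tag{2}$$
Call $q$ *saturated* if every prime $p\le w$ divides it.

A *scale* is a number $X$ with $\log X\asymp\mathcal L$. Write $[H]=\{1,\dots,H\}$ and $m=[K:\mathbf Q]$. A *cell at scale $X$* is a set $x_0+q[H]^m\subset\mathcal O_K$ whose points have size $O(X)$, with $q$ and $X/H$ polylog. It is *coprime* if $x_0$ is a unit modulo $q$. All estimates are uniform once the constants in these definitions are fixed.

A function on $[H]^m$, depending on $T$, is *uniform* if its normalised Gowers $U^s$-norm is $o(1)$ for each fixed $s\ge2$.

### Sieve estimates

We use the fundamental lemma of the sieve [IK, Chapter 6]. Suppose that, for squarefree $e$, the number of terms of a sequence divisible by $e$ is $g(e)Z+r_e$. Suppose $g$ is multiplicative, $g(p)\ll1/p$, and $g(p)$ is bounded away from 1. Then, for large $s$, the number of terms with no prime factor below $z$ is
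$$Z\prod_{p<z}(1-g(p))\,\big(1+O(\exp(-s))\big)+O\Big(\sum_{e\le z^s}|r_e|\Big).$$
The same holds when one sieves by a subset of the primes.

**Lemma 1.** *Let $q$ be saturated and polylog, and let $\mathcal B\subset\mathbf R^D$ be a bounded convex set containing a ball of radius $T^c$. Let $\Psi_j:\mathbf Z^D\to\mathcal O_{K_j}$ be boundedly many affine maps. Suppose that:*

* *their linear parts have polylog coefficients, finite cokernels and pairwise distinct kernels;*
* *no $\Psi_j$ is constant modulo a prime ideal not dividing $q$.*

*Then, for small $\varepsilon>0$ and $z\le T^\varepsilon$,*
$$\mathbb E_{x\in\mathcal B\cap\mathbf Z^D}\prod_j\nu_{K_j}^{q,z}(\Psi_j(x))=1+O(\exp(-c/3\varepsilon))+o(1).$$

*Proof.* For $p\nmid q$, let $g(p)\ll1/p$ be the density of the event $p\mid\prod_j\operatorname{Nm}\Psi_j(x)$. For $e\le T^{c/3}$, each class modulo $e$ has $\operatorname{vol}(\mathcal B)e^{-D}(1+O(eT^{-c}))$ points in $\mathcal B$. By the fundamental lemma, it suffices to show that
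$$\prod_{p<z,\ p\nmid q}\frac{1-g(p)}{\prod_j\delta_{K_j}(p)}=1+o(1).$$

For each pair of maps, Cramer's rule gives a polylog integer vector $u$ killed by one linear part and not by the other, say $\dot\Psi_i(u)=0\ne\dot\Psi_j(u)$. Suppose $p\nmid\operatorname{Nm}\dot\Psi_j(u)$. Counting along lines in direction $u$ shows that $p$ divides both $\operatorname{Nm}\Psi_i$ and $\operatorname{Nm}\Psi_j$ with density $O(p^{-2})$. Also, $\Psi_j$ is surjective modulo $p$ unless $p$ divides the order of its cokernel.

Thus the factor at $p$ is $1+O(p^{-2})$ unless $p$ divides a certain polylog integer. In that case it is $1+O(1/p)$. Now use (2). ∎

### Primes in cells

Kai's theorem [K, Theorem 2.2] states that, for all $s\ge2$ and $A>0$,
$$\|\Lambda_K-\kappa_K^{-1}\nu_K^{1,z}\|_{U^s([-X,X]^m)}\ll(\log X)^{-A},\tag{3}$$
where $(\log X)^{1/100}<\log z<(\log X)^{1/3}$. Kai's von Mangoldt function also counts elements whose norm is a proper prime power. There are $X^{m/2+o(1)}$ of these at most, so they do not affect (3).

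**Lemma 2.** *Let $C=x_0+q[H]^m$ be a coprime cell. The function $\kappa_K\delta_K(q)\Lambda_K(x_0+qh)-1$ has negligible mean on $[H]^m$. If $q$ is saturated, it is uniform.*

*Proof.* The Fourier transform of $1_C$ has polylog $L^1$-norm, and Gowers norms are invariant under modulation. Restricting (3) to $C$ and renormalising therefore loses only a polylog factor. So we may replace the function by $\nu_K^{q,z}(x_0+qh)-1$.

The mean of this function is negligible by the fundamental lemma. If $q$ is saturated, expand its Gowers norm. Each resulting average is $1+o(1)$ by Lemma 1, and the main terms cancel. ∎

### Nilsequences

We use the terminology of [GT2]. A nilsequence $\theta(h)=\Theta(g(h)\Gamma)$ on $\mathbf Z^m$ has *bounded complexity* if the filtered nilmanifold belongs to a fixed finite list, $|\Theta|\le1$, and $\Theta$ has bounded Lipschitz norm. The polynomial sequence $g$ is arbitrary. We need four known facts. In all of them, $H$ is a scale.

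**(N1) Relative inverse theorem** ([GTZ]; [DK, Theorem 5.1]). Let $f$ be real with $|f|\ll1+\nu$, where $\nu\ge0$ and $\nu-1$ is uniform. If $\mathbb E f\theta=o(1)$ for all nilsequences of bounded complexity, then $f$ is uniform.

The cited theorem treats $m=1$. The general case follows through the Freiman isomorphism $h\mapsto\sum h_j(2H)^{j-1}$, on extending $f$ by 0 and $\nu$ by 1.

**(N2) Converse** [GT1, §11]. If $f$ is uniform and $\mathbb E|f|\ll1$, then $\mathbb Ef\theta=o(1)$ for all nilsequences of bounded complexity.

The proof there applies to polynomial sequences in any number of variables. Indeed, $g$ maps cubes to Host–Kra cubes. In dimension exceeding the degree, one vertex of such a cube is a continuous function of the others. Stone–Weierstrass and the Gowers–Cauchy–Schwarz inequality then give the claim.

Given a polylog parameter $R\ge\mathcal L$, call a real polynomial $\sum\alpha_Ih^I$ of bounded degree *major at scale $H$* if some positive integer $j\le R^{O(1)}$ satisfies
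$$\|j\alpha_I\|_{\mathbf R/\mathbf Z}\le R^{O(1)}H^{-|I|}\qquad(I\ne0).$$

**(N3) Quantitative Leibman theorem** [GT2, Theorem 8.6 and erratum]. Suppose the nilmanifold has bounded dimension and degree, and an $R^{O(1)}$-rational Mal'cev basis. If $g$ is not $R^{-O(1)}$-equidistributed on $[H]^m$, then $\eta\circ g$ is major at scale $H$ for some nontrivial horizontal character $\eta$ of size $R^{O(1)}$.

**(N4) Factorisation** ([GT2, Theorem 10.2], in the form used in [GT3, §2 and Appendix B]). Let $\theta$ have bounded complexity and fix $B\ge1$. There are $R\in[\mathcal L,\mathcal L^{O_B(1)}]$ and a positive integer $l\le R^{O(1)}$ with the following property. If $P\subset[H]^m$ lies in one class modulo $l$ and has diameter at most $HR^{-C_0}$, then
$$\theta(h)=\Theta'(g'(h)\Gamma')+O(1/R)\qquad(h\in P).$$
Here $G'/\Gamma'$ is as in (N3), $|\Theta'|\le1$, $\Theta'$ has Lipschitz norm $R^{O(1)}$, and $g'$ is totally $R^{-B}$-equidistributed on $[H]^m$. The constant $C_0\ge2$ and the exponents $O(1)$ do not depend on $B$.

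## 3. Norms of primes are uniform

Let $L/K$ be an extension of number fields of degree $d$. Write $N=N_{L/K}$ and $m=[K:\mathbf Q]$. Fix an integer $M\ge1$, a unit class $y_0$ modulo $M\mathcal O_L$, and a smooth function $\phi\ge0$ with compact support in $L_\infty^\times$. For a scale $X$, put $Y=X^{1/d}$ and define the *norm weight*
$$F(x)=\sum_{y\equiv y_0\ (M),\ Ny=x}\Lambda_L(y)\phi(y/Y).$$
We have $F\ll\Lambda_K$. Indeed, at most $d$ prime ideals lie over $(x)$, and each has $O(1)$ generators in $Y\operatorname{supp}\phi$.

The norm maps $\{y\in\widehat{\mathcal O}_L^\times:y\equiv y_0\ (M)\}$ onto a coset $\mathcal N$ of an open subgroup of $\widehat{\mathcal O}_K^\times$. Choose a multiple $M_1$ of $M$ such that $\mathcal N$ is a union of unit classes modulo $M_1$. We may take $M_1$ to involve only primes dividing $M\operatorname{disc}L$.

A cell of modulus $q$ is *admissible* if $M_1\mid q$, it is coprime, and its class modulo $M_1$ lies in $\mathcal N$. For large $T$, the function $F$ vanishes on all other cells with $M_1\mid q$.

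**Proposition 3.** *There is a smooth function $\rho\ge0$, compactly supported in $K_\infty^\times$ and positive at $Ny$ whenever $\phi(y)>0$, such that every admissible cell $C=x_0+q[H]^m$ at scale $X$ has the following properties.*

*(a) The mean $\mathbb E_{x\in C}\big(\delta_K(q)F(x)-\rho(x/X)\big)$ is negligible.*

*(b) If $q$ is saturated and $qH=o(X)$, then $f(h)=\delta_K(q)F(x_0+qh)-\rho(x_0/X)$ is uniform.*

*Proof of (a).* The map $N:L_\infty^\times\to K_\infty^\times$ is a submersion. It therefore pushes $\phi(y)\,dy$ forward to $\rho_*(x)\,dx$, with $\rho_*$ smooth and positive at the required points.

Since $N$ is a homomorphism, the number of unit classes $y\bmod q$ with $y\equiv y_0\ (M)$ and $Ny\equiv x_0\ (q)$ is
$$c\,|(\mathcal O_L/q)^\times|\big/|(\mathcal O_K/q)^\times|,$$
where $c>0$ is independent of $q$ and $x_0$.

Tile these classes by cells of diameter about $Y\mathcal L^{-A}$, with $A$ large. Consider the cells that meet $Y\operatorname{supp}\phi$ and whose images straddle the boundary of the cube $x_0+q(0,H]^m$. Because $N$ is a submersion, they contain $O(X^m\mathcal L^{-A})$ points in all. On every cell, $\phi(y/Y)$ varies by $O(\mathcal L^{-A})$. Apply Lemma 2 in $L$ to the cells mapping into $C$, and sum. As $A$ is arbitrary, this gives (a) with $\rho=c\rho_*/\kappa_L$.

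*Proof of (b).* We have $|f(h)|\ll1+\kappa_K\delta_K(q)\Lambda_K(x_0+qh)$. By Lemma 2 and (N1), it suffices to prove $\mathbb Ef\theta=o(1)$ for $\theta$ of bounded complexity.

*Step 1: subdivision.* Apply (N4) with $B$ large. Partition $[H]^m$ into sets $P=h_0+l[H_1]^m$, where $H_1=\lfloor H/(lR^{C_0})\rfloor$. The leftover set has density $O(R^{-2})$ and contributes $o(1)$, since $|f|\ll\mathcal L$.

Each $P$ corresponds to a cell $C'=x_0+qP$ of modulus $q'=ql$. By (2), the non-coprime cells form a proportion $o(1)$. On them $F=0$ and $f=O(1)$, so we may discard them.

Fix a coprime $C'$; it is admissible. Take $\Theta',g'$ from (N4), and put $I=\int\Theta'$. For large $B$ we have $\mathbb E_P\theta=I+o(1)$. By (a) and (2), it remains to prove
$$\mathbb E_{x\in C'}F(x)\,\theta\Big(\frac{x-x_0}q\Big)=(I+o(1))\,\mathbb E_{x\in C'}F(x)+o(1).\tag{4}$$

*Step 2: removing the primes.* As in (a), tile the relevant $y$ by coprime cells $\mathcal D=y_1+q'[H_2]^{md}$, now with $H_2=\lfloor YR^{-C_1}\rfloor$. For a suitable $C_1$ independent of $B$, the boundary cells and the variation of $\phi$ contribute $o(1)$ to (4). For each remaining cell,
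$$h(u)=\frac{N(y_1+q'u)-x_0}{q}$$
is an integer polynomial map from $[H_2]^{md}$ into $P$.

The function $\theta\circ h$ is a nilsequence of bounded complexity, for the filtration $(G_{\lceil i/d\rceil})_i$. Lemma 2 in $L$ and (N2) give
$$\sum_u\Lambda_L(y_1+q'u)\,\theta(h(u))=\big(\mathbb E_u\theta(h(u))+o(1)\big)\sum_{y\in\mathcal D}\Lambda_L(y).$$
So (4) follows once we show that $|\mathbb E_u\Theta'(g'(h(u))\Gamma')-I|\le1/R$.

*Step 3: the norm preserves equidistribution.* Suppose this inequality fails. By (N3), there is a nontrivial horizontal character $\eta$ of size $R^{O(1)}$ such that $p\circ h$ is major at scale $H_2$, where $p=\eta\circ g'$.

A major polynomial is the sum of a constant, a rational polynomial with denominator $R^{O(1)}$, and a polynomial with small coefficients. Being major is therefore preserved, in both directions, by the substitutions $x=x_0+qh$ and $y=y_1+q'u$. It is also preserved when the scale changes by a factor $R^{O(1)}$. Hence, with $\tilde p(x)=p((x-x_0)/q)$, the polynomial $\tilde p\circ N$ is major at scale $Y$.

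The map $N$ is homogeneous of degree $d$ and has Zariski-dense image. Pullback by $N$, from forms of degree $j$ to forms of degree $jd$, is thus given by a fixed injective integer matrix. This matrix has a rational left inverse. Applying the inverse in each degree, and using $Y^{jd}=X^j$, shows that $\tilde p$ is major at scale $X$. So $p$ is major at scale $H$.

Consequently, for some $1\le j\le R^{O(1)}$, the function $\exp(2\pi i\,j\eta(g'(h)))$ is nearly constant on a cube of side $HR^{-O(1)}$. But $\exp(2\pi i\,j\eta)$ has mean zero and Lipschitz norm $R^{O(1)}$. All these exponents are independent of $B$. For large $B$ this contradicts the total $R^{-B}$-equidistribution of $g'$. ∎

## 4. Reduction of Theorem B

Adding a polynomial of degree 1 or 2 with $L_i=k_i$ does not change $\mathcal W$. We may therefore assume that the degrees are $(3)$, or $(2,1,\dots,1)$ with $r\ge3$. Put $E=k_0$ and $n=[k:\mathbf Q]$. We write $N$ for each of the norms $N_{L_i/k_i}$.

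Call a finite set $\Sigma$ of rational primes *sufficient* if every $p\notin\Sigma$ satisfies the following:

* $p>6n\sum\deg P_i$, and $p$ is unramified in every $L_i$;
* above $p$, the $a_i$ are integral, and the $b_i$ and $\operatorname{disc}(\prod P_i)$ are units.

Let $S$ consist of the archimedean places of $k$ and the places above $\Sigma$.

**Proposition 4.** *Let $\Sigma$ be sufficient. For each $v\in S$, let $(\lambda_v,\mu_v,(y_{i,v}))$ be a local solution of (1), with each $y_{i,v}$ invertible, and a unit if $v$ is finite. Then, to any prescribed accuracy and for all large $T$, there is a solution $(\lambda,\mu,(y_i))$ over $k$ such that:*

* *$y_i\in\mathcal O_{L_i}$ and $\operatorname{Nm}y_i$ is squarefree;*
* *$y_i$ is close to $y_{i,v}$ for finite $v\in S$;*
* *$y_i/T^{1/d_i}$ is close to $y_{i,\infty}=(y_{i,v})_{v\mid\infty}$.*

We prove this in §§5–6. Such a solution is an integral point of $\mathcal W$ at every $v\notin S$. Indeed, $\lambda$ and $\mu$ are integral because $\mathcal O_E\otimes\mathcal O_v=\mathcal O_v[a_0]$. Squarefreeness shows that they do not both vanish modulo $v$, and that each $y_i$ has at most one vanishing coordinate modulo $v$.

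**Proposition 4 implies Theorem B.** Take an adelic point $(\lambda_v,\mu_v,(\xi_{i,v}))$. Choose a sufficient $\Sigma$ such that $S$ contains $v_0$ and all places where approximation is required. By the implicit function theorem, we may assume that $\xi_{i,v}$ is invertible for $v\in S$.

By Dirichlet's theorem for ray classes, choose $c_i\in L_i^\times$ close to $\xi_{i,v}$ at the finite places of $S$, such that its divisor outside $S$ is one prime $\mathfrak q_i$ of absolute degree one. Take the $\mathfrak q_i$ over distinct rational primes, and add these primes to $\Sigma$.

At each new place $v$, replace the local point as follows. Put $\mu_v=1$. Choose $\lambda_v\in\mathcal O_v$ so that, for every $i$, the elements $\lambda_v-a_i$ and $Nc_i$ have the same valuations above $v$:

* If $v$ lies under no $\mathfrak q_i$, avoid the roots of $\prod P_j$ modulo $v$.
* If $v$ lies under $\mathfrak q_i$, lift the simple root $a_i\bmod\mathfrak q_i$ so that $P_i(\lambda_v)$ has valuation one.

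In unramified extensions every unit is the norm of a unit. We thus obtain a point of $\mathcal W(\mathcal O_v)$ for which every $\xi_{i,v}/c_i$ is a unit.

Apply Proposition 4 with $b_iNc_i$ in place of $b_i$ and with $y_{i,v}=\xi_{i,v}/c_i$. Then $\xi_i=c_iy_i$ gives a solution of (1). It remains to rescale it.

Let $\varpi$ generate a positive power of the prime $v_0$. The group
$$\Big(k_\infty^\times\times\prod_{v\in S\text{ finite},\ v\ne v_0}\mathcal O_v^\times\Big)\Big/\mathbf R_{>0}\mathcal O_k^\times$$
is compact, so arbitrarily high powers of $\varpi$ come close to its identity. Hence there are $\sigma\in k^\times$, units outside $v_0$, and arbitrarily large reals $\tau$, such that $\sigma$ is close to 1 at the finite places of $S\setminus\{v_0\}$ and $\sigma/\tau$ is close to 1 in $k_\infty$.

Put $J=\prod d_i$ and $T=\tau^J$. The pair $(\lambda,\mu)$ is a linear function of $N\xi_0$. So the point
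$$\big(\sigma^{-J}\lambda,\ \sigma^{-J}\mu,\ (\sigma^{-J/d_i}\xi_i)\big)\in\mathcal W(k)$$
approximates the local points on $S\setminus\{v_0\}$ and is integral outside $S$. ∎

In §§5–6, the integers $M\mid M_1\mid M_2$ are fixed powers of $\prod_{p\in\Sigma}p$. The modulus $M$ encodes the accuracy required at the finite places. We write $\zeta_v=Ny_{0,v}$.

## 5. One quadratic point and any number of rational points

Here $[E:k]=2$. Use $\zeta=(\lambda-a_0\mu)/b_0\in E$ as a coordinate. The equations become
$$\zeta=Ny_0,\qquad \ell_i(\zeta)=Ny_i\quad(1\le i\le r),$$
where the $\ell_i(\zeta)=\operatorname{Tr}_{E/k}(\gamma_i\zeta)$ are pairwise non-proportional linear forms. We look for $\zeta=ux$, where $u$ and $x$ are norms of primes and $u$ has polylog size.

### Set-up

For $i\ge1$, let $F_i$ be a norm weight for $L_i/k$ at scale $T$. We use the class $(y_{i,v})\bmod M$ and a bump function at $y_{i,\infty}$. Its density $\rho_i$ is positive on a compact neighbourhood $\Omega_i$ of $\ell_i(\zeta_\infty)$. Define $F_0$ in the same way for $L_0/E$, at scale $X=T/U$, where $U=\mathcal L^B$ and $B$ is a large constant.

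Choose $M_1$ to work for all these weights, and choose $M_2$ with $\ell_i(M_2\mathcal O_E)\subset M_1\mathcal O_k$. Put
$$W=\operatorname{lcm}\Big(M_2,\prod_{p\le w}p\Big)\ll\mathcal L^2.$$
Choose $\zeta_*\in\mathcal O_E$ congruent to $(\zeta_v)$ modulo $M_2$, such that $\zeta_*$ and all $\ell_i(\zeta_*)$ are units modulo $W$. This is possible because, at primes outside $\Sigma$, we can take $\mu=1$ and let $\lambda$ avoid the roots of $\prod P_i$.

Apply Proposition 3(a) with $U$ in the role of $T$ and a fixed modulus. It gives $\gg U^{2n}/\log U$ primes $u=Ny'$ with $y'\equiv1\ (M_2)$ and $y'/U^{1/d_0}$ in any fixed small neighbourhood of 1. Each value of $\operatorname{Nm}u$ occurs $O(1)$ times. For large $B$, the pigeonhole principle gives a set $\mathcal A$ of these primes with distinct absolute norms, all in one unit class $u_*\bmod W$, and with
$$|\mathcal A|\ge\mathcal L^{2r+2}.$$

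Let $\mathcal B$ be a cell of modulus $W$ in the class $\zeta_*u_*^{-1}$, lying near $X\zeta_\infty$, with diameter a small constant times $X$. We choose the neighbourhoods so that $\ell_i(ux)/T$ stays in a fixed compact subset of the interior of $\Omega_i$ for $u\in\mathcal A$ and $x\in\mathcal B$. Put
$$\beta=\delta_E(W)F_0,\qquad f_i(t)=\frac{\delta_k(W)F_i(t)}{\rho_i(t/T)}\quad(t/T\in\Omega_i),$$
and set $f_i=0$ elsewhere. The cell $\mathcal B$ is admissible for $F_0$, so $\mathbb E_{\mathcal B}\beta\gg1$.

It suffices to find $x\in\mathcal B$ with $\beta(x)>0$ and
$$\Phi(x):=\mathbb E_{u\in\mathcal A}\prod_{i=1}^rf_i(\ell_i(ux))>0.$$
For then $x=Ny''$, and $y_0=y'y''$ is a product of two primes with different norms. It satisfies the approximation conditions, as do the primes $y_i$ counted by the $f_i$.

Fix a small $\varepsilon>0$, and put
$$\nu_E=\nu_E^{W,T^\varepsilon},\qquad \nu=\tfrac12\big(1+\nu_k^{W,T^\varepsilon}\big).$$
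By Mertens' theorem, $\beta\ll\varepsilon^{-1}\nu_E$ and $1+f_i\ll\varepsilon^{-1}\nu$. All these functions are $O(\mathcal L)$.

Write $\mathcal E$ for any quantity of the form $O(\varepsilon^{-O(1)}\exp(-c/\varepsilon))+o(1)$. Here $c>0$ and the implied constants are independent of $\varepsilon$, and $o(1)$ refers to $T\to\infty$ with $\varepsilon$ fixed.

### The correlation estimate

**Lemma 5.** *For distinct $u,u'\in\mathcal A$, both*
$$\mathbb E_{x\in\mathcal B}\,\nu_E(x)\prod_if_i(\ell_i(ux))\quad\text{and}\quad \mathbb E_{x\in\mathcal B}\,\nu_E(x)\prod_if_i(\ell_i(ux))f_i(\ell_i(u'x))$$
*equal $1+\mathcal E$.*

*Proof.* List the linear forms in $x$ that occur as $\psi_0,\dots,\psi_s$. Since $r\ge3$, we have $s\ge2$.

These forms are pairwise non-proportional. Indeed, $\gamma_iu/(\gamma_ju')$ has valuations 1 and 0 at $(u)$ and its conjugate prime, so it does not lie in $k$. Also, no form vanishes identically modulo a prime $\mathfrak p\nmid W$ of $k$. This is because the trace pairing is perfect modulo $\mathfrak p$ and $\gamma_iu$ is not divisible by $\mathfrak p\mathcal O_E$.

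Lemma 1 gives $\mathbb E\nu_E=1+\mathcal E$. By telescoping and relabelling, it suffices to prove that
$$Z:=\mathbb E_{x\in\mathcal B}\,\nu_E(x)\prod_{j=0}^sg_j(\psi_j(x))=\mathcal E.$$
Here $g_0=f_i-1$ for the index $i$ belonging to $\psi_0$, and each other $g_j$ is 1 or one of $f_1,\dots,f_r$.

By Cramer's rule, there are a positive polylog multiple $q$ of $W$ and nonzero polylog vectors $e_0,\dots,e_s\in W\mathcal O_E$ such that
$$\psi_j(e_j)=0\quad(0\le j\le s),\qquad \psi_0(e_j)=q\quad(1\le j\le s).$$
Non-proportionality gives $\psi_j(e_{j'})\ne0$ for $j\ne j'$.

Let $H=\lfloor T\mathcal L^{-A}\rfloor$ with $A$ large. Replace $x$ by $x+\sum_{j\ge1}h_je_j$ and average over $h_j\in[H]^n\subset\mathcal O_k$. This changes $Z$ by $o(1)$.

The factor $g_j$ does not depend on $h_j$. Apply Cauchy–Schwarz successively for $j=1,\dots,s$. At step $j$, bound the copies of $g_j$ by $O(\varepsilon^{-1})\nu$ and duplicate $h_j$ into $h_j^0,h_j^1$. Write $x_\omega=x+\sum_{j\ge1}h_j^{\omega_j}e_j$ for $\omega\in\{0,1\}^s$. We obtain
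$$|Z|^{2^s}\ll\varepsilon^{-O(1)}\,|\mathbb E_{x,h}\,\Pi\,\Xi|+o(1),\tag{5}$$
where
$$\Pi=\prod_\omega g_0(\psi_0(x_\omega)),\qquad \Xi=\prod_\omega\nu_E(x_\omega)\prod_{j=1}^s\ \prod_{\omega:\,\omega_j=0}\nu(\psi_j(x_\omega)).$$
The other factors produced by Cauchy–Schwarz are averages of subproducts of $\Xi$. They are $O(1)$ by Lemma 1, whose hypotheses we check below.

The product $\Pi$ is invariant under $x\mapsto x+h_0e_0$. At a cost of $o(1)$, we may therefore replace $\Xi$ by
$$\overline\Xi=\mathbb E_{h_0\in[H]^n}\Xi(x+h_0e_0,h).$$
Put $\Pi^+=\prod_\omega\nu(\psi_0(x_\omega))$. Then
$$|\mathbb E\,\Pi(\overline\Xi-1)|^2\ll\varepsilon^{-O(1)}\,\mathbb E\,\Pi^+\cdot\mathbb E\,\Pi^+(\overline\Xi-1)^2.\tag{6}$$

Expand the square, which duplicates $h_0$. The affine maps that occur are $x+\sum_{j=0}^sh_j^{\omega_j}e_j$ and their images under the $\psi_j$. Each distinct map occurs at most once in each product. Different maps depend on different sets of the variables $h_j^0,h_j^1$, so their kernels are distinct. The dependence on $x$ gives finite cokernels, and non-constancy modulo primes not dividing $W$. Thus Lemma 1 applies, and each of the three averages in the expansion is $1+\mathcal E$. Hence (6) is $\mathcal E$.

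It remains to show that $\mathbb E\,\Pi=o(1)$. By (2), $\psi_0(x)$ is a unit modulo $q$ for all but a proportion $o(1)$ of $x\in\mathcal B$. For the exceptional $x$, the function $f_i$ vanishes on the whole class of $\psi_0(x)$ modulo $q$, so $\Pi=1$.

For any other $x$, put $g(h)=g_0(\psi_0(x)+qh)$ on $[sH]^n$. The corresponding cell is admissible for $F_i$. On it, $\rho_i$ varies by $o(1/\mathcal L)$. Moreover $\delta_k(q)/\delta_k(W)=1+o(1)$ by (2). So $g$ is uniform by Proposition 3(b).

Now $\mathbb E_h\Pi$ is the $2^s$-th power of the box norm of $g(h_1+\dots+h_s)$. For $s\ge2$, restricting the variables to subsets does not increase an unnormalised box norm. Embedding in a group $(\mathbf Z/H')^n$ with $H'\asymp H$ therefore gives $\mathbb E_h\Pi\ll\|g\|_{U^s}^{2^s}=o(1)$. Together with (5) and (6), this proves the lemma. ∎

### Conclusion

The terms $u=u'$ contribute $O(\mathcal L^{2r+1}/|\mathcal A|)=o(1)$ to $\mathbb E\,\nu_E\Phi^2$. So Lemmas 1 and 5 give $\mathbb E_{\mathcal B}\,\nu_E(\Phi-1)^2=\mathcal E$. If $\Phi$ vanished wherever $\beta>0$, we would have
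$$1\ll\mathbb E_{\mathcal B}\beta=\mathbb E_{\mathcal B}\,\beta(\Phi-1)^2\ll\varepsilon^{-1}\mathcal E.$$
This is false for small $\varepsilon$ and large $T$. Proposition 4 follows for the degrees $(2,1,\dots,1)$. ∎

## 6. One cubic point

Here $[E:k]=3$. Let $\gamma\in\mathcal O_E$ be a multiple of $b_0/P_0'(a_0)$ by a power of $M$. It is a unit outside $S$. Put
$$\langle u,x\rangle=\operatorname{Tr}_{E/k}(\gamma ux).$$
By Euler's trace formula, $b_0ux\in k+ka_0$ if and only if $\langle u,x\rangle=0$. In particular $\langle1,\zeta_v\rangle=0$ for $v\in S$.

Put $z=\mathcal L^6$ and $Q=\mathcal L^B$, with $B$ large. Define $U,V$ by $UV=T$ and $U^2=QV$.

Let $\alpha$ be a norm weight for $L_0/E$ at scale $U$, with class $1\bmod M$ and a bump function at 1. Let $M_1,\mathcal N,\rho$ be its data. Choose $M_2\in M_1\operatorname{Tr}(\gamma\mathcal O_E)$. Let $\beta$ be a norm weight at scale $V$, with class $(y_{0,v})\bmod M_2$ and a sufficiently narrow bump function at $y_{0,\infty}$. Then $\alpha,\beta\ll\mathcal L$ and $\sum\beta\gg V^{3n}$.

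For $x\ne0$ put $\Gamma_x=\{u\in\mathcal O_E:\langle u,x\rangle=0\}$. For a function $g$ put
$$\mathcal S(g)=\sum_x\beta(x)\sum_{u\in\Gamma_x}g(u).$$
It suffices to show that $\mathcal S(\alpha)>0$. This gives primes $y',y''$ of different norms, and $y_0=y'y''$ is as required. We compare $\alpha$ with
$$\alpha_0(u)=\rho(u/U)\,1_{u\bmod M_1\in\mathcal N}\,\nu_E^{1,z}(u)\ll\mathcal L.$$

### Lattice facts

For $0\ne u\in\mathcal O_E$, its *content* $\mathfrak c(u)$ is the smallest ideal of $\mathcal O_k$ with $u\in\mathfrak c(u)\mathcal O_E$. Call $u$ *primitive* if its content is trivial. Prime elements are primitive. For any ideal $\mathfrak c$, there are $O(U^{3n}/\operatorname{Nm}\mathfrak c^3)$ nonzero elements of $\mathfrak c\mathcal O_E$ of size $O(U)$.

Let
$$\mathsf H(u)=\operatorname{Nm}\mathfrak c(u)^{-1}\prod_{\sigma:k\to\mathbf C}\|\sigma u\|$$
be the height on $\mathbf P(E)\cong\mathbf P^2(k)$. The map $\langle u,\cdot\rangle$ has Jacobian $\asymp\prod\|\sigma u\|$, and its image in $\mathcal O_k$ has index $\asymp\operatorname{Nm}\mathfrak c(u)$. So $\Gamma_u$ has rank $2n$ and covolume $\asymp\mathsf H(u)$.

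Define a cross product by $\langle u'',u\times u'\rangle=\det(u'',u,u')$. We scale the determinant over $k$ so that $\mathcal O_E\times\mathcal O_E\subset\mathcal O_E$. The lattice $u\times\mathcal O_E$ contains $2n$ independent vectors of $\Gamma_u$ of size $O(|u|)$. Hence
$$\#\{x\in\Gamma_u:|x|\ll V\}\ll V^{2n}/\mathsf H(u)\qquad(|u|\ll V).\tag{7}$$

### The main term

Put $U_1=V^{1/2}Q^{-1/(8n)}$. Call $x$ *bad* if $\Gamma_x$ has a nonzero vector shorter than $U_1$. By Schanuel's theorem [Sc], $\mathbf P^2(k)$ has $O(t^3)$ points of height at most $t$. Summing (7) over points of height $O(U_1^n)$ shows that the number of bad $x$ of size $O(V)$ is
$$\ll V^{2n}U_1^{2n}=V^{3n}Q^{-1/4}.$$
So the remaining $x$ carry $\beta$-mass $\gg V^{3n}$.

Fix such an $x$ with $\beta(x)>0$. Then $\Gamma_x$ has covolume $\asymp V^n$. By Minkowski's second theorem, it has a basis of vectors of length
$$\ll V^n/U_1^{2n-1}\le UQ^{-1/4}.$$
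We check the local conditions for sieving $\Gamma_x$.

* **At infinity.** The point $x/V$ is close to $\zeta_\infty$, and $\langle1,\zeta_\infty\rangle=0$. So $\Gamma_x\otimes\mathbf R$ contains a ball of radius $\asymp U$ on which $\rho(u/U)\gg1$.
* **At $\Sigma$.** We have $\langle1,x\rangle\in M_2\mathcal O_k$. As $x$ is primitive and a unit above $\Sigma$, we also have $\langle M_1\mathcal O_E,x\rangle=M_1\operatorname{Tr}(\gamma\mathcal O_E)$. So some $u_0\in\Gamma_x$ satisfies $u_0\equiv1\ (M_1)$.
* **At $p<z$ with $p\notin\Sigma$.** Let $\mathfrak p\mid p$ be a prime of $k$. The reduction of $\Gamma_x$ is a plane in $\mathcal O_E/\mathfrak p$. It contains no nonzero ideal, since $\gamma x$ is a unit there and the trace pairing is perfect. By dimension it lies in no maximal ideal. So $p\mid\operatorname{Nm}u$ has density at most $3n/p\le1/2$ on $\Gamma_x$.

The ball contains $\asymp U^{2n}/V^n=Q^n$ points of $u_0+M_1\Gamma_x$. For $e\le Q^{1/10}$, they are equidistributed modulo $eM_1\Gamma_x$ with relative error $O(eQ^{-1/4})$. Apply the fundamental lemma with $s=B/60$. The total remainder is $O(Q^{n-1/20})$. For large $B$ we get
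$$\sum_{u\in\Gamma_x}\alpha_0(u)\gg Q^n(\log z)^{-O(1)}.$$

Let $\alpha_1$ be the restriction of $\alpha_0$ to primitive elements. A non-primitive $u$ in the support of $\alpha_0$ has $\operatorname{Nm}\mathfrak c(u)\ge z$ and $\mathsf H(u)\asymp U^n/\operatorname{Nm}\mathfrak c(u)$. By (7),
$$\mathcal S(\alpha_0-\alpha_1)\ll\mathcal L^2U^{2n}V^{2n}\sum_{\operatorname{Nm}\mathfrak c\ge z}\operatorname{Nm}\mathfrak c^{-2}\ll\mathcal L^2z^{-1}V^{3n}Q^n.$$
Therefore
$$\mathcal S(\alpha_1)\gg V^{3n}Q^n(\log\mathcal L)^{-O(1)}.\tag{8}$$

### The error term

Put $\Delta=\alpha-\alpha_1$. It is supported on primitive elements. Let $q$ be a polylog multiple of $M_1$. Tile $\mathcal O_E$ by cells $C$ of modulus $q$ and diameter about $U\mathcal L^{-A}$, with $A$ fixed. We claim that
$$\sum_C\Big|\sum_{u\in C}\Delta(u)\Big|\ll\mathcal LU^{3n}/z.\tag{9}$$

The integer $q$ has $O(1)$ prime factors $p\ge z$. On an admissible cell, Proposition 3(a) and the fundamental lemma evaluate the means of $\alpha$ and $\alpha_0$. Up to negligible errors, they equal the mean of $\rho(u/U)$ multiplied by
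$$\prod_{p\mid q}\delta_E(p)^{-1}\quad\text{and}\quad\prod_{p\mid q,\ p<z}\delta_E(p)^{-1},$$
respectively. These differ by $O(\mathcal L/z)$.

On the other cells $\alpha=0$. There, $\alpha_0(u)=0$ unless $\operatorname{Nm}u$ is divisible by a prime $p\mid q$ with $p\ge z$. Such $u$ number $O(U^{3n}/z)$. Finally, $\alpha_0-\alpha_1$ has total mass $O(\mathcal LU^{3n}/z^2)$. This proves (9).

For any $x\ne0$, the condition $u\times u'\in\mathcal O_kx$ is an equivalence relation on the primitive elements of $\Gamma_x$. Indeed, locally at $\mathfrak p$ the module $\Gamma_x$ is free of rank two, and the condition says that $u$ and $u'$ have the same image in $\mathbf P^1(\mathcal O_k/\mathfrak p^j)$, for some $j\ge0$ depending only on $x$ and $\mathfrak p$. Consequently
$$D(x)=\sum_{u,u'\in\Gamma_x,\ u\times u'\in\mathcal O_kx}\Delta(u)\Delta(u')\ge0.$$
For primitive $x$ the condition always holds, so $D(x)=(\sum_{\Gamma_x}\Delta)^2$.

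Choose a smooth $\chi\ge0$, compactly supported in $E_\infty^\times$, with $\chi(x/V)\ge1$ on the support of $\beta$. Cauchy–Schwarz gives
$$\mathcal S(\Delta)^2\ll\mathcal L^2V^{3n}\sum_{x\in\mathcal O_E}\chi(x/V)D(x).\tag{10}$$
In the last sum write $u\times u'=tx$, with $t\in\mathcal O_k$.

*The terms $t=0$.* Here $u'$ is a unit multiple of $u$, which leaves $O(1)$ choices in the support of $\Delta$. By (7), these terms contribute
$$\ll\mathcal L^2U^{2n}V^{2n}=\mathcal L^2V^{3n}Q^n.$$

*The terms $t\ne0$.* We have $|\sigma t|\ll U^2/V=Q$ at every embedding $\sigma$ of $k$. So there are $O(Q^n)$ values of $t$, and each satisfies $|\sigma t|\gg Q^{1-n}$. A fixed $t$ contributes $\sum_u\Delta(u)G_t(u)$, where
$$G_t(u)=\sum_{u':\ u\times u'\in t\mathcal O_E}\Delta(u')\,\chi\Big(\frac{u\times u'}{tV}\Big).$$

Let $u$ lie in the support of $\Delta$. Since $u$ is primitive, it extends locally to a basis of $\mathcal O_E$. The congruence therefore confines $u'$ to a proportion $O(\operatorname{Nm}t^{-2})$ of the classes modulo $q=M_1\operatorname{Nm}t$.

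The cutoff confines each $\sigma u'$ to within $O(U|\sigma t|/Q)$ of the line through $\sigma u$. So $u'$ lies in a convex region of volume $O(U^{3n}Q^{-2n}\operatorname{Nm}t^2)$ whose inradius is $\gg UQ^{-n}$. As $q$ is polylog, we obtain
$$G_t(u)\ll\mathcal LU^{3n}Q^{-2n}.$$

On a cell of modulus $q$ and diameter $U\mathcal L^{-A}$, the function $G_t$ varies by $O(\mathcal L^{1-A}Q^nU^{3n})$. Take $A$ large. In each cell meeting the support of $\Delta$, replace $G_t$ by its value at a point of that support. By (9), the terms $t\ne0$ contribute in total
$$\ll Q^n\cdot\mathcal LU^{3n}z^{-1}\cdot\mathcal LU^{3n}Q^{-2n}=\mathcal L^2z^{-1}V^{3n}Q^{2n}.$$

Since $Q\ge z$, (10) now gives
$$\mathcal S(\Delta)\ll\mathcal L^2z^{-1/2}V^{3n}Q^n=\mathcal L^{-1}V^{3n}Q^n.$$
With (8), this shows that $\mathcal S(\alpha)>0$ for large $T$. This completes the proof of Proposition 4, and hence of Theorems A and B. ∎
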